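\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{result}[theorem]{Result}
\newenvironment{demo}[1][Proof]{\par\noindent\emph{\textbf{#1:}}}{\hfill$\square$\par\medskip}
\newcommand{\topic}[1]{\par\medskip\noindent{\bf $\rhd$ #1}\\}
\newcommand{\step}[1]{\par\medskip\noindent{\it $\rhd$ #1}\\}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Gg}{\mathfrak{G}}
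\renewcommand{\d}{\,{\rm d}}
\newcommand{\Ker}{\operatorname{Ker}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Generic absence of breathers in nonlinear Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A breather of the equation $u_{tt}-u_{xx}+F(u)=0$ is a non-stationary solution which is periodic in time and localized in space. The sine-Gordon equation has breathers, but it has been expected since the 1980s that a typical equation has none. The known results in this direction concern small solutions, perturbations of given solutions or special classes of nonlinearities.

We prove that, for a generic smooth $F$, there is no breather of any amplitude, period or rate of decay. Periodicity is not essential: for a generic $F$, every solution which stays within $O(1/|x|)$ of a vacuum at both ends, uniformly in time, is stationary. We also treat analytic and odd nonlinearities. In particular, the generic non-existence of small breathers proved by Gomide, Guardia, Seara and Zeng holds for all amplitudes.

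The strategy comes from the work of Joly and Percie du Sert on generic synchrony in networks.
\end{abstract}

\section{Introduction}

We begin with an informal account of the problem, organized around the example of the sine-Gordon equation. The precise statements are Theorems \ref{th_loc}, \ref{th_breather} and \ref{th_analytic}, and a specialist can start with Section \ref{sect_def}.

\topic{Breathers}
Consider the nonlinear Klein--Gordon equation
\begin{equation}\label{kg}
u_{tt}-u_{xx}+F(u)=0,\qquad (x,t)\in\RR^2,\quad u(x,t)\in\RR .
\end{equation}
For $F(u)=\sin u$, it has the solutions
\begin{equation}\label{sg}
u(x,t)=4\arctan\Big(\frac{\kappa}{\omega}\,\frac{\sin \omega t}{\cosh \kappa x}\Big),\qquad \kappa^2+\omega^2=1 ,
\end{equation}
which oscillate forever without sending any energy to infinity. They are called \emph{breathers}. The same equation has \emph{wobbling kinks}, which are periodic solutions with different limits at $x=\pm\infty$, see \cite{Segur}. We use the word breather for both.

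The existence of \eqref{sg} is surprising. The nonlinearity creates harmonics $e^{ij\omega t}$, and those with $|j|\omega>1$ are free to travel to infinity. A breather therefore requires infinitely many cancellations, and no symmetry of \eqref{kg} accounts for them. This suggests that a typical equation has no breather. Our first result confirms it.

\begin{result}{\rm Breathers are exceptional}

For a generic smooth function $F$, the equation \eqref{kg} has no breather and no wobbling kink.
\end{result}

\topic{Other localized motions}
One may also look for localized solutions which are quasi-periodic, chaotic, or which connect two stationary states. Any such solution would be a coherent structure other than a soliton. Their absence is part of the expected long-time behavior of generic Hamiltonian equations, see \cite{Komech}.

\begin{result}{\rm Localized solutions are stationary}

For a generic smooth function $F$, a solution of \eqref{kg} whose tails are $O(1/|x|)$, uniformly for $t\in\RR$, does not depend on time.
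\end{result}

\topic{Analytic and odd nonlinearities}
The nonlinearities of field theory are usually analytic and often odd. A property which is generic among smooth functions need not be generic in these smaller classes, so they require a separate proof.

\begin{result}{\rm Breathers are exceptional in analytic classes}

For a generic odd analytic function $f(u)=O(u^5)$, the equation $u_{tt}-u_{xx}+u-\frac13u^3-f(u)=0$ has no breather tending to $0$ at infinity.
\end{result}

\topic{The strategy}
Joly and Percie du Sert \cite{JP} prove that, in a generic network of differential equations, two cells are synchronous only if the structure of the network forces it. Their key idea is that any other synchrony is an infinitely overdetermined constraint. They break it with an infinite-dimensional family of perturbations, built so that the different places where a perturbation acts cannot cancel each other. The remaining terms are compact and cannot compensate for such a family. A transversality theorem of Henry \cite{Henry} then concludes, without any non-degeneracy assumption on the solutions.

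We apply this idea to the constraint of emitting no radiation. The difficulty is that a perturbation $g(u)$ depends on one variable, while the solution depends on two. A bump placed at the value $c$ acts along the whole level set $\{u=c\}$ of a solution that we do not know. We observe that a narrow bump radiates mostly from the points where this level set is tangent to a light ray, and that these contributions all have the same sign. The tails are too smooth to absorb them. In analytic or odd classes, we use instead perturbations which resonate with the tail of the breather.

\topic{Previous works}
The existence problem for breathers is discussed by Brezis \cite{Brezis}, and Coron \cite{Coron} found a lower bound for their period. Taking $x$ as the evolution variable, a breather becomes an intersection of two finite-dimensional invariant manifolds in an infinite-dimensional space. This point of view, which we use throughout, goes back to \cite{EKNS,Weinstein}. Non-existence under structural assumptions on $F$ is proved in \cite{Vuillermot}. The rigidity of the family \eqref{sg} under perturbations of the sine is studied by Kichenassamy \cite{Kich}, Denzler \cite{Denzler} and Birnir, McKean and Weinstein \cite{BMW}. The idea of testing a perturbation against radiating waves, used in Section \ref{sect_analytic}, appears in \cite{Denzler,BMW} and in the nonlinear Fermi golden rule of \cite{Sigal,SW}.

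Much is known for small amplitudes. Segur and Kruskal \cite{SK} gave a formal argument against small breathers in the $\phi^4$ model. Kowalczyk, Martel and Mu\~noz \cite{KMM} excluded small breathers that are odd in $x$, for odd nonlinearities. The closest result to ours is due to Gomide, Guardia, Seara and Zeng \cite{GGSZ}. They compute the exponentially small obstruction predicted in \cite{SK} and deduce that small single-bump breathers do not exist for generic odd analytic nonlinearities. Our method gives no such asymptotic formula, but it needs no assumption on the size or the shape of the solution. To our knowledge, generic non-existence without a smallness assumption was open, both for smooth and for analytic nonlinearities.

\section{The Klein--Gordon dynamics: definitions, notations and main results}\label{sect_def}

\subsection{The equation}

We endow $\Cc^k(\RR)$, $k\leq\infty$, with the topology of uniform convergence of the derivatives on compact sets. It is a Fr\'echet space, hence a Baire space. A subset is {\bf generic} if its complement is contained in a countable union of closed sets with empty interior. We write $\Cc^k_b$ for the functions whose derivatives up to order $k$ are continuous and bounded.

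A {\bf solution} is a continuous function on $\RR^2$ which satisfies \eqref{kg} in the sense of distributions. It is {\bf stationary} if it does not depend on $t$. A {\bf vacuum} is a number $a$ with $F(a)=0$ and $F'(a)>0$, and its {\bf mass} is $m=\sqrt{F'(a)}$. We set
$$\Lambda_F(a)=3F'(a)F'''(a)-5F''(a)^2 .$$
This number is negative at the vacua of the sine-Gordon and $\phi^4$ models.

\subsection{Localized solutions and breathers}

\begin{defi}
A solution $u$ is {\bf localized} if there are vacua $a_-,a_+$ and a constant $K$ such that
\begin{equation}\label{loc}
|u(x,t)-a_\pm|\leq \frac K{1+|x|}\qquad\text{for all }\pm x\geq0\text{ and }t\in\RR .
\end{equation}
\end{defi}

For periodic solutions, we require no rate of decay. The circle $\TT=\RR/T\ZZ$ carries its normalized measure, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\TT)$. We often write $u(x)$ for $u(x,\cdot)$.

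\begin{defi}
A {\bf breather} of period $T>0$ is a non-stationary solution $u\in\Cc^0(\RR,H^1(\TT))\cap\Cc^1(\RR,L^2(\TT))$ such that, for some real numbers $a_\pm$,
$$\|u(x)-a_\pm\|_{H^1}+\|u_x(x)\|\longrightarrow0\qquad\text{as }x\to\pm\infty .$$
\end{defi}

Averaging \eqref{kg} in time shows that $F(a_\pm)=0$. The energy of the evolution in $x$ is conserved and its value can be read at infinity. This gives, for both signs and all $x$,
\begin{equation}\label{energy}
\|u_x(x)\|^2+\|u_t(x)\|^2=2\int_\TT\Big(\int_{a_\pm}^{u(x,t)}F\Big)\d t .
\end{equation}

\subsection{Main results}

\begin{theorem}\label{th_loc}
Let $4\leq k\leq\infty$. There is a generic set $\Gg\subset\Cc^k(\RR)$ such that, for all $F\in\Gg$, every localized solution of \eqref{kg} is stationary.
\end{theorem}

\begin{theorem}\label{th_breather}
Let $4\leq k\leq\infty$. There is a generic set $\Gg\subset\Cc^k(\RR)$ such that, for all $F\in\Gg$, the equation \eqref{kg} has no breather.
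\end{theorem}

In the third statement, solutions take their values in the interval where $F$ is defined.

\begin{theorem}\label{th_analytic}
Let $0<r\leq\infty$ and $F_0\in\Cc^4((-r,r))$, with $F_0(0)=0$ and $F_0'(0)=1$. Let $\Bc$ be a separable Banach space, continuously embedded in $\Cc^4((-r,r))$, whose elements satisfy $f(0)=f'(0)=0$. Assume that, for some $l_0$, the space $\Bc$ contains the monomials $u^{2l+1}$, $l\geq l_0$. Then, for a generic $f\in\Bc$, the following holds with $F=F_0+f$.
\begin{enumerate}[(i)]
\item No breather satisfies $\sup_t|u(x,t)|=O(e^{-\beta|x|})$ with $\beta>0$.
\item There is no breather with $a_\pm=0$ and with period $T\notin2\pi\NN$.
\item If $\Lambda_F(0)<0$, there is no breather at all with $a_\pm=0$.
\end{enumerate}
\end{theorem}

For the class of \cite{GGSZ}, take $F_0(u)=u-u^3/3$ and let $\Bc$ consist of the series $\sum_{l\geq2}f_lu^{2l+1}$ with $\sum|f_l|r^{2l+1}<\infty$. Then $\Lambda_F(0)=-6$ and (iii) applies.

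\section{Transversality and regularity tools}

\subsection{Henry's theorem}

A bounded operator between Hilbert spaces is \emph{left-Fredholm} if its kernel is finite-dimensional and its range is closed. This property is stable under compact perturbations. We will use the following case of \cite[Theorem 5.4]{Henry}, see also \cite[Theorem 3.2]{JP}.

\begin{theorem}[Henry]\label{th_Henry}
Let $\Mc$ be an open subset of a separable Hilbert space, $\Bc$ a separable Banach space and $\Nc$ a Hilbert space. Let $\Phi:\Mc\times\Bc\to\Nc$ be of class $\Cc^1$. Assume that, at each zero $(z,f)$ of $\Phi$,
\begin{enumerate}[(i)]
\item the operator $D_z\Phi$ is left-Fredholm,
\item the range of $D_f\Phi$ has an infinite-dimensional image in the quotient of $\Nc$ by the range of $D_z\Phi$.
\end{enumerate}
Then, for a generic $f\in\Bc$, the map $\Phi(\cdot,f)$ has no zero.
\end{theorem}

\subsection{The evolution in the space variable}

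If a solution $u$ is of class $\Cc^1$ near the line $x=R$, then d'Alembert's formula gives, for $x\leq R$,
\begin{equation}\label{dalembert}
u(x,t)=u^{\rm free}(x,t)+\frac12\int_x^R\int_{t-(y-x)}^{t+(y-x)}F(u(y,\tau))\d\tau\d y ,
\end{equation}
where $u^{\rm free}$ solves the free wave equation with the same Cauchy data on $x=R$. The same formula for a difference, together with Gronwall's lemma, shows that two solutions which agree for large $x$ agree everywhere. In particular, \emph{a solution which is stationary for large $x$ is stationary}.

\begin{lemma}\label{lem_strip}
Let $N\geq1$ and let $u$ be a solution of class $\Cc^1$ near $x=R$. Assume that $u$ maps the strip $S=[R_1,R]\times\RR$ into a compact interval $J$, that $F\in\Cc^{N-1}(J)$ and that $(u(R),u_x(R))\in\Cc^N_b\times\Cc_b^{N-1}$. Then $u\in\Cc^N_b(S)$. Its norm is bounded in terms of $N$, $R-R_1$, $\sup_S|u|$, $\|F\|_{\Cc^{N-1}(J)}$ and the norm of the Cauchy data.
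\end{lemma}
\begin{demo}
We have $u^{\rm free}\in\Cc^N_b(S)$. The first derivatives of the double integral in \eqref{dalembert} are integrals of $F(u)$ along characteristic segments. Thus, for $0\leq j\leq N-1$, a bound for $u$ in $\Cc^j_b(S)$ yields a bound in $\Cc_b^{j+1}(S)$.
\end{demo}

\subsection{Smoothness of the tails}

We now show that a tail of size $O(1/x)$ is smooth, with bounds that only involve $F$ near the limit value. This will play the role of compactness. We set $s=x-|t|/2$ and $W_\sigma=\{s>\sigma\}$.

\begin{lemma}\label{lem_wedge}
Let $\sigma\geq1$ and $\mu\in\RR$. If $w_{tt}-w_{xx}+\mu w=h$ in $W_\sigma$, then
$$\iint_{W_{\sigma+1}}s^{-1/2}(w_t^2+w_x^2)\leq C(1+|\mu|)\iint_{W_\sigma}\big(s^{-1/2}w^2+s^{3/2}h^2\big)$$
whenever the right-hand side is finite. The constant $C$ is universal.
\end{lemma}
\begin{demo}
The weights change by a bounded factor under small translations. So it is enough to prove the estimate for a mollification of $w$ in time. Then all the time derivatives of $w$ belong to $L^2(W_{\sigma+1/2},s^{-1/2})$. By the equation, so do those of $w_{xx}$. By interpolation on unit intervals in $x$, so do those of $w_x$. We have
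$$hw_x=\partial_t(w_tw_x)-\tfrac12\partial_x(w_t^2+w_x^2-\mu w^2).$$
Let $q=(\sqrt s-\sqrt{\sigma+1})_+$. We multiply by $q\,\zeta(s/M)$, where $\zeta$ is a compactly supported cut-off equal to $1$ on $[0,1]$, and we integrate by parts. The terms containing $\zeta'$ are bounded by a multiple of $\iint_{s\geq M}s^{-1/2}(w^2+w_t^2+w_x^2)$, which tends to $0$ as $M\to\infty$. Since $|q_t|=q_x/2$, we get
$$\iint qhw_x\geq\iint q_x\Big(\frac{w_t^2+w_x^2}4-\frac{|\mu|}2w^2\Big).$$
In $W_{\sigma+1}$, we have $q_x=\frac12s^{-1/2}$ and $q|hw_x|\leq\frac18q_xw_x^2+4s^{3/2}h^2$. The estimate follows.
\end{demo}

\begin{prop}\label{prop_tail}
Let $p\geq2$ be an integer, $R_0\geq1$ and $K>0$. Let $J$ be an interval containing a zero $a$ of $F$, with $\|F\|_{\Cc^p(J)}\leq K$. Let $u$ be a solution such that $u(x,t)\in J$ and $|u(x,t)-a|\leq K/x$ for $x\geq R_0$. Then, for each $R\geq R_0+2p+3$, the function $u$ is of class $\Cc^1$ near $x=R$ and
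$$\|u(R)-a\|_{\Cc_b^{p-1}}+\|u_x(R)\|_{\Cc_b^{p-2}}\leq C(p,K,R_0,R).$$
\end{prop}
\begin{demo}
We may assume that $a=0$. Write $F(u)=\mu u-f(u)$ with $f(0)=f'(0)=0$. On a time interval $I$ of length $1$, the chain rule and the Gagliardo--Nirenberg inequalities give the usual tame estimate
\begin{equation}\label{tame}
\|\partial_t^jf(u)\|_{L^2(I)}\leq C\|u\|_{L^\infty(I)}\|u\|_{H^j(I)}\leq\frac{CK}x\|u\|_{H^j(I)},\qquad 0\leq j\leq p .
\end{equation}
We prove by induction on $j\leq p+1$ that $u,\dots,\partial_t^ju$ are bounded in $L^2(W_{R_0+2j},s^{-1/2})$. For $j=0$, this follows from
$$\iint_{W_{R_0}}s^{-1/2}x^{-2}=4\int_{R_0}^\infty s^{-3/2}\d s<\infty .$$
Assume it for some $j\leq p$. Since $s\leq x$, summing the squares of \eqref{tame} over unit intervals and integrating in $x$ bounds $h=\partial_t^jf(u)$ in $L^2(W_{R_0+2j+1},s^{3/2})$. Lemma \ref{lem_wedge} with $w=\partial_t^ju$ then bounds $\partial_t^{j+1}u$, and also $\partial_t^ju_x$, in $L^2(W_{R_0+2j+2},s^{-1/2})$.

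On the unit square centered at $(R,0)$, we thus have $L^2$ bounds for $\partial_t^ju$ if $j\leq p+1$ and for $\partial_t^ju_x$ if $j\leq p$. The equation gives one for $\partial_t^ju_{xx}$ if $j\leq p-1$. If $\varphi$, $\varphi_t$, $\varphi_x$ and $\varphi_{xt}$ are square integrable on a square, then $\varphi$ is continuous and these four norms control its supremum. We apply this to $\partial_t^ju$ for $j\leq p-1$ and to $\partial^j_tu_x$ for $j\leq p-2$. As the assumptions are invariant under time translations, the bounds hold along the whole line $x=R$.
\end{demo}

The change $x\mapsto-x$ gives the corresponding statements on the left. Taking $p=4$ and using Lemma \ref{lem_strip}, we obtain the following.

\begin{coro}\label{coro_C3}
Let $F\in\Cc^4(\RR)$ and let $u$ be a solution satisfying \eqref{loc}, where $a_\pm$ are zeros of $F$. Then $u$ is of class $\Cc^3_b$ on each strip $|x|\leq R$. The bound is uniform when $K$ and $a_\pm$ are bounded and $F$ stays in a bounded subset of $\Cc^4(\RR)$.
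\end{coro}

\section{A perturbation which forces radiation}\label{sect_perturb}

We say that $(x_0,t_0)$ is a {\bf characteristic point} of $u$ at level $c$ if $u=c$ and $|u_t|=|u_x|\neq0$ at this point. This means that the level set is a curve tangent to a light ray. With $D_\pm=\partial_t\pm\partial_x$, the equation reads $D_-D_+u=-F(u)$. Two devices will allow us to remove characteristic points.

\step{Trick 1: Putting the bump in a high derivative.}
Fix $c\in\RR$, $n\geq1$ and $N\geq2$. Let $\chi\geq0$ be smooth, compactly supported and equal to $1$ on $[-1,1]$. Let $\zeta$ be smooth, supported in $|u-c|<1/(2n)$ and equal to $1$ near $c$. For small $\eta>0$, we set
\begin{equation}\label{def_g}
g_\eta(u)=\zeta(u)\int_{-\infty}^u\frac{(u-v)^{N-1}}{(N-1)!}\,\eta^{-3/4}\chi\Big(\frac{v-c}\eta\Big)\d v .
\end{equation}
The bump has integral $O(\eta^{1/4})$, so that
\begin{equation}\label{est_g}
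\|g_\eta\|_{\Cc_b^{N-1}}=O(\eta^{1/4}),\qquad g_\eta^{(N)}(u)=\eta^{-3/4}\chi\Big(\frac{u-c}\eta\Big)+O(\eta^{1/4}).
\end{equation}
A light ray tangent to the level $c$ stays in the bump for a time at least of order $\eta^{1/2}$. The perturbation is small, but the integral of its $N$-th derivative along this ray is large.

\step{Trick 2: Giving the same sign to all contributions.}
The ray may meet the level $c$ at many other points, possibly in a degenerate way. However, the leading term of $D_+^N[g_\eta(u)]$ is $g_\eta^{(N)}(u)(D_+u)^N$. If $N$ is even, its large part is non-negative everywhere. So we need no information about these other points.

\begin{prop}[Generic absence of characteristic points]\label{prop_char}
Let $4\leq k\leq\infty$. For a generic $F\in\Cc^k(\RR)$, no localized solution has a characteristic point at a level $c\in\QQ\setminus\{a_-,a_+\}$.
\end{prop}
\begin{demo}
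For $n\geq1$ and $c\in\QQ$, let $\Zc_{n,c}$ be the set of $F$ for which there exist numbers $a_\pm$, $x_0$ and a solution $u$ such that
\begin{enumerate}[(a)]
\item $F(a_\pm)=0$, $|a_\pm|\leq n$ and $|a_\pm-c|\geq1/n$,
\item the bound \eqref{loc} holds with $K=n$,
\item $u=c$ and $|u_t|=|u_x|\geq1/n$ at the point $(x_0,0)$.
\end{enumerate}
These conditions imply that $|u|\leq2n$ and $|x_0|<n^2$. By invariance under time translations, it suffices to show that each $\Zc_{n,c}$ is closed and has empty interior.

\step{Step 1: The set $\Zc_{n,c}$ is closed.}
Let $F_i\to F$ with $F_i\in\Zc_{n,c}$. By Corollary \ref{coro_C3}, the associated solutions are bounded in $\Cc^3$ on every strip. Along a subsequence, they converge locally in $\Cc^2$, and the numbers $a_\pm$ and $x_0$ converge too. The equation and the conditions (a)--(c) pass to the limit.

\step{Step 2: Uniform bounds for a perturbed equation.}
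Assume that $\Zc_{n,c}$ has an interior point $F_*$. We can choose $F_*$ of class $\Cc^\infty$. By \eqref{est_g}, if $N$ is a large enough even integer, then $F_\eta=F_*+g_\eta$ belongs to $\Zc_{n,c}$ for all small $\eta$. This also holds for $k=\infty$, because a basic neighborhood involves finitely many derivatives. Let $u$, $a_\pm$ and $x_0$ be associated with $F_\eta$. They depend on $\eta$, but the constants below do not.

Set $R_0=2n^2$. For $\pm x\geq R_0$, the solution takes its values in the interval $|u-a_\pm|\leq1/(2n)$, where $F_\eta=F_*$. Proposition \ref{prop_tail} with $p=N+3$ gives a fixed $R>R_0$ such that the Cauchy data on $x=\pm R$ are bounded in $\Cc_b^{N+2}\times\Cc_b^{N+1}$. Lemma \ref{lem_strip} now has three consequences.
\begin{itemize}
\item The solution is of class $\Cc^{N+2}$ for $|x|\leq R$, since $F_\eta$ is smooth.
\item It is bounded in $\Cc^N$ for $|x|\leq R$, since $F_\eta$ is bounded in $\Cc^{N-1}([-2n,2n])$.
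\item It is bounded in $\Cc^{N+1}$ for $R_0\leq|x|\leq R$, since only $F_*$ is involved there.
\end{itemize}

\step{Step 3: Integration along the tangent ray.}
Changing $x$ into $-x$ if necessary, we have $D_-u=0$ and $|D_+u|\geq2/n$ at $(x_0,0)$. Along the ray $\gamma(x)=(x,x_0-x)$, differentiation with respect to $x$ is $-D_-$. The equation, the chain rule and Step 2 give, for $|x|\leq R$,
$$\frac{\rm d}{{\rm d}x}\big[(D_+^{N+1}u)\circ\gamma\big]=D_+^N[F_\eta(u)]=\eta^{-3/4}\chi\Big(\frac{u-c}\eta\Big)(D_+u)^N+O(1),$$
where the functions are evaluated at $\gamma(x)$. Indeed, the other terms of the chain rule involve at most $N-1$ derivatives of $F_\eta$ and at most $N$ derivatives of $u$. Since $D_+^{N+1}u$ is bounded at $x=\pm R$, we obtain
\begin{equation}\label{contradiction}
\eta^{-3/4}\int_{-R}^R\Big[\chi\Big(\frac{u-c}\eta\Big)(D_+u)^N\Big](\gamma(x))\d x\leq C .
\end{equation}
The integrand is non-negative. The tangency and the $\Cc^2$ bound give $|u(\gamma(x))-c|\leq C(x-x_0)^2$. So the integrand is at least $n^{-N}$ on an interval of length $\eta^{1/2}/C$ around $x_0$. The left-hand side of \eqref{contradiction} is thus at least $\eta^{-1/4}/C$, which is impossible for small $\eta$.
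\end{demo}

\section{Generic stationarity of localized solutions}\label{sect_loc}

To prove Theorem \ref{th_loc}, it remains to show that a non-stationary localized solution has a characteristic point at a rational level other than $a_\pm$. No genericity is involved in this part. Our first lemma will also be used in Section \ref{sect_analytic}.

\begin{lemma}\label{lem_fast}
Let $F\in\Cc^2$ and let $a$ be a vacuum of mass $m$. Let $u$ be a solution such that $\sup_t|u(x,t)-a|=O(e^{-\nu x})$ as $x\to+\infty$, for every $\nu<m$. Then $u$ is stationary.
\end{lemma}
\begin{demo}
By translation and scaling, we assume that $a=0$ and $m=1$. Let $R$ be large and let $E$ be the space of continuous functions on $x\geq R$ for which the norm $\sup e^{3x/2}|h|$ is finite. The operator
$$(Gh)(x,t)=\frac12\int_x^\infty\int_{t-(y-x)}^{t+(y-x)}h(y,\tau)\d\tau\d y$$
has norm at most $4/9$ on $E$. The function $Gh$ is the only solution of $z_{xx}-z_{tt}=h$ in $E$. Indeed, a free wave satisfies $z(x,t)=z(x+y,t+y)+z(x+y,t-y)-z(x+2y,t)$, and we can let $y\to\infty$.

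Since $F(u)-u=O(u^2)$ belongs to $E$, there exists $z\in E$ with $z=G(z+F(u)-u)$. Then $\ell=u-z$ solves $\ell_{tt}-\ell_{xx}+\ell=0$ and is $O(e^{-\nu x})$ for all $\nu<1$. We claim that $\ell$ does not depend on $t$. To see this, we may mollify $\ell$, so that its derivatives have the same decay. For $x_1>R+1$ and $\varphi\in\Cc_c^\infty(\RR\setminus\{0\})$, set
$$\psi(x,t)=\int e^{i\tau t}\varphi(\tau)\,\frac{\sinh\big((x-x_1)\sqrt{1-\tau^2}\big)}{\sqrt{1-\tau^2}}\d\tau .$$
This function solves the same linear equation and is a Schwartz function of $t$. The quotient is entire in $\tau$, and $|{\rm Re}\sqrt{1-\tau^2}|$ is bounded by a constant less than $1$ on a complex neighborhood of the support of $\varphi$. By Cauchy's estimates, the norms of $\psi(x)$ and $\psi_x(x)$ in $L^1(\RR)$ are $O(e^{\nu_0x})$ for some $\nu_0<1$. The quantity $\int(\ell\psi_x-\ell_x\psi)\d t$ is independent of $x$ and tends to $0$, so it vanishes. Its value at $x_1$ shows that the Fourier transform of $\ell(x_1,\cdot)$ is supported in $\{0\}$. This bounded function is therefore constant, which proves the claim.

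It follows that, for each $\tau$, the function $w(x,t)=u(x,t+\tau)-u(x,t)$ belongs to $E$. It satisfies $w_{xx}-w_{tt}=Vw$, with $|V|\leq2$ if $R$ is large. Thus $w=G(Vw)$ and $\|w\|_E\leq\frac89\|w\|_E$. So $u$ is stationary for large $x$, hence everywhere.
\end{demo}

\begin{prop}[Solutions with timelike level sets]\label{prop_timelike}
Let $F\in\Cc^4(\RR)$ and let $u$ be a localized solution such that $|u_t|\leq|u_x|$ everywhere. Then $u$ is stationary.
\end{prop}
\begin{demo}
We assume that $a_+=0$ and that its mass is $1$. By Corollary \ref{coro_C3}, $u$ is of class $\Cc^2$. Fix $\nu\in(0,1)$ and set $\varepsilon^2=(1-\nu^2)/2$. Let $V=F(u)/u$, with $V=1$ where $u=0$. Choose $R$ such that $V\geq1-\varepsilon^2$ for $x\geq R$.

\step{Step 1: The tail is monotone.}
At a point where $u_x=0$, we also have $u_t=0$. Expanding the inequality $|u_t|\leq|u_x|$ in each of the two variables, we find that
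\begin{equation}\label{hessian}
|u_{tt}|\leq|u_{xt}|\leq|u_{xx}|
\end{equation}
at this point. Thus $F(u)=u_{xx}-u_{tt}$ is non-positive at a local maximum of $u(\cdot,t)$ and non-negative at a local minimum. So $v=|u|$ has no positive local maximum with respect to $x$ in the region $x>R$. Since $v$ tends to $0$, it is non-increasing in $x$ there.

If $u(x_0,t)=0$ with $x_0>R$, then $u(\cdot,t)$ vanishes on $[x_0,\infty)$. By \eqref{hessian}, all the first and second derivatives of $u$ vanish at $(x_0,t)$. Therefore $v$ is of class $\Cc^2$ for $x>R$, with
$$v_{xx}=v_{tt}+Vv\qquad\text{and}\qquad|v_t|\leq-v_x .$$

\step{Step 2: The tail decays fast.}
The function $\rho(t)=1/\cosh(\varepsilon t)$ satisfies $\rho''\geq-\varepsilon^2\rho$. For $t_0\in\RR$, set $y(x)=\int v(x,t)\rho(t-t_0)\d t$. Since $v\geq0$, we have $y''\geq\nu^2y$ on $(R,\infty)$ in the sense of distributions. As $y$ tends to $0$, the maximum principle gives $y(x)\leq Ce^{-\nu x}$, with $C$ independent of $t_0$. The inequality $|v_t|\leq-v_x$ implies that $v(x+1,t_0)\leq v(x,t)$ for $|t-t_0|\leq1$. Hence $v(x+1,t_0)\leq Cy(x)$. Since $\nu<1$ is arbitrary, Lemma \ref{lem_fast} applies.
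\end{demo}

\begin{demo}[Proof of Theorem \ref{th_loc}]
Let $F$ belong to the generic set of Proposition \ref{prop_char} and let $u$ be a localized solution. By Proposition \ref{prop_timelike}, it suffices to show that $|u_t|\leq|u_x|$.

Assume on the contrary that $|u_t|>|u_x|$ on a segment $\{x_0\}\times[t_0,t_1]$ with $t_0<t_1$. The values of $u$ on this segment contain a compact interval $J$ which has non-empty interior and avoids $a_\pm$. Choose $R$ such that $u(x,t)\notin J$ for $|x|\geq R$.

Let $c\in J\cap\QQ$. Starting from the segment, we follow the level set $\{u=c\}$ to the right, as a graph $t=\tau(x)$, as long as $|u_t|>|u_x|$. We have $|\tau'|<1$ and the graph stays in $x<R$. So it has an end point, where $u=c$ and $|u_t|=|u_x|$. This point is not characteristic, hence it is a critical point of $u$. It lies in the rectangle $[-R,R]\times[t_0-2R,t_1+2R]$, which does not depend on $c$.

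The values of $u$ at its critical points in this rectangle form a closed set. This set contains $J\cap\QQ$, hence $J$. This contradicts Sard's theorem for the $\Cc^2$ function $u:\RR^2\to\RR$.
\end{demo}

\section{Generic absence of breathers}\label{sect_breathers}

\subsection{Smooth nonlinearities}

We must show that a breather satisfies \eqref{loc}. The delicate case is the one where a harmonic of the frequency equals the mass, since the decay may then fail to be exponential. We use a Lyapunov function of Chetaev type.

\begin{prop}[Decay of breathers]\label{prop_decay}
Let $F\in\Cc^4$ and let $u$ be a breather of period $T$, such that $a_+$ is a vacuum of mass $m$. If $mT\notin2\pi\NN$ or if $\Lambda_F(a_+)<0$, then $\sup_t|u(x,t)-a_+|$ decays exponentially as $x\to+\infty$. If $\Lambda_F(a_+)>0$, it is $O(1/x)$.
\end{prop}
\begin{demo}
We assume that $a_+=0$ and $m=1$, and we write $F(u)=u+bu^2+du^3+O(u^4)$. Primes denote derivatives in $x$. Let $A=1+\partial_t^2$ on $L^2(\TT)$. Its positive spectral subspace is finite-dimensional. Its kernel is spanned by $\cos t$ and $\sin t$ if $T\in2\pi\NN$, and it is trivial otherwise.

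\step{Step 1: A change of variables.}
Let $z=\rho\cos(t+\phi)$, with $\rho\geq0$, be the projection of $u(x)$ on $\Ker A$. We set
$$Q=-b\rho^2\Big(\frac12-\frac{\cos2(t+\phi)}6\Big),\qquad u=z+Q+w .$$
Then $Q$ is a quadratic function of $z$, $AQ=-bz^2$, and $w$ is orthogonal to $\Ker A$. We split $w=w_++w_-$ according to the sign of $A$. Let $\varepsilon=\|u\|_{H^1}$, which tends to $0$, and let $D=\|w\|_{H^1}^2+\rho^4$. A direct computation gives $\int z^3=0$ and
$$\frac b2\langle z^2,Q\rangle+\frac d4\int z^4=\lambda\rho^4,\qquad\text{where }\lambda=\frac{9d-10b^2}{96}=\frac{\Lambda_F(0)}{192}.$$
Thus the identity \eqref{energy} and the equation become
\begin{align}
\|u'\|^2&=\langle Aw,w\rangle+2\lambda\rho^4+O(\varepsilon D),\label{nf1}\\
u''&=Aw+2bz(Q+w)+dz^3+O_{L^\infty}(D).\label{nf2}
\end{align}
Set $\theta=1$ if $\Ker A\neq\{0\}$ and $\lambda>0$, and $\theta=0$ otherwise. If $\theta=0$, our assumptions give $\rho=0$ or $\lambda<0$. The left-hand side of \eqref{nf1} is non-negative and $-\langle Aw_-,w_-\rangle$ controls $\|w_-\|_{H^1}^2$. So, for large $x$,
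\begin{equation}\label{nf3}
\|u'\|^2\leq CD\qquad\text{and}\qquad D\leq C(\|w_+\|^2+\theta\rho^4).
\end{equation}

\step{Step 2: The Lyapunov function.}
Let $Y=w_++\theta(z+2Q)$ and $I=\langle u',Y\rangle$. Only finitely many Fourier modes are involved, so $I$ is of class $\Cc^1$. The function $Y$ is an orthogonal projection of $u$ plus a quadratic function of $z$. Hence $\langle u',Y'\rangle\geq-C\varepsilon\|u'\|^2$. By \eqref{nf2} and $AQ=-bz^2$,
$$\langle u'',Y\rangle=\langle Aw_+,w_+\rangle+4\theta\lambda\rho^4+O(\varepsilon D).$$
With \eqref{nf3}, we obtain $I'\geq D/C$ for large $x$. Since $I$ tends to $0$,
$$H(x):=\int_x^\infty D\leq C|I(x)|\leq C\big(D(x)+\theta D(x)^{3/4}\big).$$
As $H'=-D$, the function $H$ decays exponentially if $\theta=0$, and $H=O(x^{-3})$ if $\theta=1$. By \eqref{nf3}, the same holds for $\int_x^\infty\|u'\|^2$. We now bound $\|u(x)\|\leq\int_x^\infty\|u'\|$ by the Cauchy--Schwarz inequality, on unit intervals in the first case and on dyadic intervals in the second. This gives the announced decay in $L^2(\TT)$. Finally, \eqref{energy} yields $\|u(x)\|_{H^1}\leq C\|u(x)\|$, so the decay is uniform in $t$.
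\end{demo}

\begin{demo}[Proof of Theorem \ref{th_breather}]
For $n\geq1$, consider the set of $F$ such that $F'(a)\Lambda_F(a)\neq0$ at each zero $a\in[-n,n]$. It is open. To see that it is dense, start from a polynomial $F$ with simple real zeros and replace it by $F+\varepsilon F^3$. For small $\varepsilon$, the zeros in $[-n,n]$ are unchanged, and $\Lambda_F(a)$ is increased by $18\varepsilon F'(a)^4$.

Let $F$ belong to all these sets and to the generic set of Theorem \ref{th_loc}, and assume that $u$ is a breather. If $F'(a_+)<0$, the right-hand side of \eqref{energy} is non-positive for large $x$. Then $u$ is constant there, hence stationary, which is excluded. The same argument applies to $a_-$, so both limits are vacua. By Proposition \ref{prop_decay} at both ends, $u$ is localized. This contradicts Theorem \ref{th_loc}.
\end{demo}

\subsection{Analytic and odd nonlinearities}\label{sect_analytic}

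The perturbations \eqref{def_g} are not analytic, and making them odd would destroy the sign used in Trick 2. We will instead apply Theorem \ref{th_Henry}. After a dilation of $(x,t)$, the period is $2\pi$ and the equation becomes
\begin{equation}\label{kgmu}
\Box u+\mu F(u)=0,\qquad \Box=\partial_t^2-\partial_x^2,\quad\mu>0 .
\end{equation}
From now on, $\TT=\RR/2\pi\ZZ$, and $h_j(x)$ is the $j$-th Fourier coefficient of $h(x,\cdot)$. For $\delta>0$, we introduce the separable Hilbert spaces
$$\Nc=\{h,~e^{\delta|x|}h\in L^2(\RR\times\TT)\},\qquad\Xc=\{v,~~v,v_x,v_t,\Box v\in\Nc\}.$$
The energy estimate for $\Box$ on unit intervals in $x$ shows that $\Xc\subset\Cc^0(\RR,H^1)\cap\Cc^1(\RR,L^2)$, with
\begin{equation}\label{embed}
\|v(x)\|_{H^1}+\|v_x(x)\|\leq Ce^{-\delta|x|}\|v\|_\Xc .
\end{equation}
Let $P=\Box+\mu$. We set $\kappa_j=\sqrt{\mu-j^2}$ if $j^2<\mu$ and $\lambda_j=\sqrt{j^2-\mu}$ otherwise. If $v\in\Xc$ and $Pv=h$, then
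\begin{equation}\label{modes}
v_j(x)=\int_\RR\frac{e^{-\kappa_j|x-y|}}{2\kappa_j}h_j(y)\d y\quad\text{or}\quad v_j(x)=-\int_x^\infty\frac{\sin\lambda_j(y-x)}{\lambda_j}h_j(y)\d y
\end{equation}
respectively. The last kernel is $y-x$ if $\lambda_j=0$.

In the next two statements, $F\in\Cc^4((-r,r))$ satisfies $F(0)=0$ and $F'(0)=1$, and $u\in\Xc$ is a non-stationary solution of \eqref{kgmu} with $\sup|u|<r$.

\begin{lemma}\label{lem_asympt}
There exist integers $n_\pm\geq1$ with $n_\pm^2<\mu$, and numbers $A_\pm>0$ and $\phi_\pm$, such that, with $\kappa_\pm=\kappa_{n_\pm}$,
$$e^{\kappa_\pm|x|}u(x,t)\longrightarrow A_\pm\cos(n_\pm t+\phi_\pm)\qquad\text{as }x\to\pm\infty,\text{ uniformly in }t.$$
\end{lemma}
\begin{demo}
Let $\beta\geq\delta$ be the supremum of the $\nu$ such that $\sup_t|u|=O(e^{-\nu x})$ as $x\to+\infty$. Lemma \ref{lem_fast} shows that $\beta<\sqrt\mu$. Choose $\beta'\in(\beta,2\beta)$ such that no $\kappa_j$ lies in $(\beta,\beta']$. Then $Pu=\mu(u-F(u))$ is $O(e^{-\beta'x})$.

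By \eqref{modes} and Minkowski's inequality, the sum of the modes with $j^2\geq\mu$ is $O(e^{-\beta'x})$ in $H^1(\TT)$. Each other mode has the form $u_j=c_je^{-\kappa_jx}+O(e^{-\beta'x})$, and $c_j=0$ if $\kappa_j<\beta$. By definition of $\beta$, there must be some $j$ with $\kappa_j=\beta$ and $c_j\neq0$. This index is unique up to its sign, and $j\neq0$ because $\beta<\sqrt\mu$. The other end is treated in the same way.
\end{demo}

\begin{prop}[Infinitely many independent perturbations]\label{prop_rank}
Let $L=\Box+\mu F'(u)$ and let $S$ be the linear span of the functions $u^{2l+1}$, $l\geq l_0$. Then $S\cap L\Xc$ has infinite codimension in $S$.
\end{prop}
\begin{demo}
We work in $L^1(\RR,L^2(\TT))$, whose norm is denoted by $\|\cdot\|_1$. Let $\overline S$ be the closure of $S$ in this space. For $j>\sqrt\mu$, we measure the radiation of a source $h$ in the $j$-th harmonic by
$$\Gamma_j(h)=\int_\RR h_j(x)e^{i\lambda_jx}\d x .$$
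We have $|\Gamma_j(h)|\leq\|h\|_1$ and $|\Gamma_j(h)|\leq\|h_t\|_1/j$. Moreover, $\Gamma_j(Pv)=0$ for all $v\in\Xc$. Assume that the codimension in the statement is finite.

\step{Step 1: The norm of $\Gamma_j$ on $\overline S$ is $O(1/j)$.}
For $v\in\Xc$, set $|v|_*=\sup_x\big(\|v_x(x)\|+(1+|x|)^{-1}\|v(x)\|_{H^1}\big)$. By \eqref{modes} and Minkowski's inequality,
$$|v|_*\leq C_0\big(\|Pv\|_1+\|v(0)\|\big).$$
The last term is only needed when $j^2=\mu$ for some $j$. For this mode, we use $|v_j'|\leq\int|h_j|$ and integrate from $0$.

Write $L=P-V$, where $V=\mu(1-F'(u))$ satisfies $\|V(x)\|_{H^1}\leq Ce^{-\delta|x|}$. By Ascoli's theorem, the map $v\mapsto(Vv,v(0))$ is compact from $(\Xc,|\cdot|_*)$ to $L^1(\RR,L^2)\times L^2$. A compact operator has arbitrarily small norm on suitable subspaces of finite codimension. So there is such a subspace $\Xc_0\subset\Xc$ on which $|v|_*\leq2C_0\|Lv\|_1$. For $v\in\Xc_0$, we get
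$$|\Gamma_j(Lv)|=|\Gamma_j(Vv)|\leq\frac1j\|\partial_t(Vv)\|_1\leq\frac Cj\|Lv\|_1 .$$
The space $S_0=S\cap L\Xc_0$ has finite codimension in $S$. Hence $\overline S$ is the topological direct sum of the closure of $S_0$ and of a finite-dimensional subspace of $S$. On the latter, $\|h_t\|_1\leq C\|h\|_1$. We conclude that
\begin{equation}\label{upper}
|\Gamma_j(h)|\leq\frac Cj\|h\|_1\qquad\text{for all }h\in\overline S+i\overline S\text{ and }j>\sqrt\mu .
\end{equation}

\step{Step 2: A source which resonates with the tail.}
Let $l$ be a large odd integer, $j=ln_+$ and $\sigma=\lambda_j/\kappa_+$. For $0\leq\varepsilon\leq1$, set $G_\varepsilon(y)={\rm sign}(y)|y|^{\varepsilon+i\sigma}$. For $\varepsilon>0$, the function $h^\varepsilon=G_\varepsilon(u)$ satisfies $\|h^\varepsilon\|_1\leq C/\varepsilon$, with $C$ independent of $l$.

This function belongs to $\overline S+i\overline S$. Indeed, by dominated convergence, it is a limit of functions $G(u)$ where $G$ is odd, continuous and zero near $0$. Such a $G$ can be written $y^{2l_0+1}\tilde G(y^2)$, and we approximate $\tilde G$ uniformly by polynomials.

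For $\pm x>0$, we have $h^\varepsilon=e^{-(\varepsilon+i\sigma)\kappa_\pm|x|}G_\varepsilon(e^{\kappa_\pm|x|}u)$. Let $b_\pm(x,\varepsilon)$ be the $j$-th Fourier coefficient of the last factor. By Lemma \ref{lem_asympt}, it is bounded. As $(x,\varepsilon)\to(\pm\infty,0)$, it converges to the $j$-th coefficient $b_\pm$ of $G_0(A_\pm\cos(n_\pm t+\phi_\pm))$. By the choice of $\sigma$,
$$\varepsilon\Gamma_j(h^\varepsilon)=\varepsilon\int_0^\infty e^{-\varepsilon\kappa_+x}b_+(x,\varepsilon)\d x+\varepsilon\int_{-\infty}^0e^{\varepsilon\kappa_-x}e^{i(\sigma\kappa_-+\lambda_j)x}b_-(x,\varepsilon)\d x .$$
As $\varepsilon\to0$, the first term tends to $b_+/\kappa_+$. The second tends to $0$ because $\sigma\kappa_-+\lambda_j>0$. Thus the two tails cannot cancel, and \eqref{upper} gives $|b_+|\leq C/l$.

\step{Step 3: The size of the resonance.}
Since $l$ is odd, Cauchy's beta integral gives, with $\Gamma$ denoting Euler's function,
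$$|b_+|=\frac1\pi\Big|\int_{-\pi/2}^{\pi/2}(\cos t)^{i\sigma}\cos(lt)\d t\Big|=\frac{|\Gamma(1+i\sigma)|}{|\Gamma(1+\bar\zeta)\Gamma(1-\zeta)|},\qquad\zeta=\frac{l-i\sigma}2 .$$
By the reflection formula, the denominator equals $\pi|\zeta|/\cosh(\pi\sigma/2)$, and $|\Gamma(1+i\sigma)|^2=\pi\sigma/\sinh(\pi\sigma)$. Therefore
$$|b_+|^2=\frac{2\sigma\coth(\pi\sigma/2)}{\pi(l^2+\sigma^2)} .$$
As $l\to\infty$, we have $\sigma\sim ln_+/\kappa_+$. So $|b_+|$ is of order $l^{-1/2}$, in contradiction with Step 2.
\end{demo}

\begin{demo}[Proof of Theorem \ref{th_analytic}]
Fix a rational $\delta>0$. Let $\Mc$ be the set of $(u,\mu)\in\Xc\times(0,\infty)$ such that $\sup|u|<r$, $u_t\not\equiv0$ and $\mu-\delta^2\neq j^2$ for all $j\in\ZZ$. By \eqref{embed}, this set is open and
$$\Phi(u,\mu,f)=\Box u+\mu(F_0+f)(u)$$
defines a map of class $\Cc^1$ from $\Mc\times\Bc$ to $\Nc$. We check the assumptions of Theorem \ref{th_Henry} at a zero of $\Phi$.

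After conjugation by $e^{\pm\delta x}$, the operator $P$ is a Fourier multiplier on $\RR\times\TT$. The squared modulus of its symbol is
$$(\xi^2-\delta^2+\mu-j^2)^2+4\delta^2\xi^2\geq(1+\xi^2+j^2)/C .$$
Indeed, the left-hand side never vanishes. For large $(\xi,j)$, its second term gives the bound if $|\xi|\geq|j|/2$, and its first term does otherwise. Adding the estimates for the two weights, we get $\|v\|_\Xc\leq C\|Pv\|_\Nc$. So $P$ is left-Fredholm. The multiplication by the decaying function $V$ is compact from $\Xc$ to $\Nc$. Hence the partial derivative $(v,\tilde\mu)\mapsto Lv+\tilde\mu F(u)$ is left-Fredholm, which is Assumption (i). The range of $D_f\Phi$ contains $S$, so Assumption (ii) follows from Proposition \ref{prop_rank}.

Thus $\Phi(\cdot,f)$ has no zero for a generic $f$. We intersect these generic sets over all rational $\delta>0$. If a breather decays exponentially, then by \eqref{energy} so do $\|u_x(x)\|$ and $\|u_t(x)\|$. After the dilation, it gives a zero of $\Phi$ for some rational $\delta$. This proves (i). Statements (ii) and (iii) follow from (i) and Proposition \ref{prop_decay}.
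\end{demo}

\section{Further results and discussions}

\subsection{Moving structures}

A Lorentz transformation preserves \eqref{kg} and sends the line $x=\beta t$, $|\beta|<1$, to the line $x=0$. So Theorem \ref{th_loc} has the following consequence.

\begin{coro}
Let $F$ belong to the generic set of Theorem \ref{th_loc} and let $|\beta|<1$. If a solution satisfies \eqref{loc} with $x$ replaced by $x-\beta t$ in the bound and in the sign condition, for some vacua $a_\pm$, then it is a travelling wave $u(x,t)=U(x-\beta t)$.
\end{coro}

Stationary solutions cannot be excluded in the same way. Those which tend to a vacuum at both ends are homoclinic orbits of the planar Hamiltonian system $u_{xx}=F(u)$, and they exist for a non-empty open set of nonlinearities.

\subsection{Questions left open}

Our proofs rely on Baire's theorem, so they do not decide whether a given equation, such as the $\phi^4$ model, has large breathers. For non-periodic solutions, the rate $1/|x|$ is used in Proposition \ref{prop_tail}, and we do not know whether it can be dropped. When $\Lambda_F(0)\geq0$, Theorem \ref{th_analytic} does not cover slowly decaying breathers with period in $2\pi\NN$, although Theorem \ref{th_breather} excludes them in the smooth class. Finally, the sign argument of Section \ref{sect_perturb} is specific to one space dimension.

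\end{document}
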